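\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cL}{\mathcal L}
\newcommand{\de}{\delta}

\begin{document}
\title[Fractional Hamilton-Jacobi equations]{An anomalous rate of gradient blow-up\\
for the fractional diffusive Hamilton-Jacobi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of boundary gradient blow-up for
$$u_t+\Ds u=|\nabla u|^p,\qquad 2s<p<s/(1-s),$$
with zero exterior condition, in any smooth bounded domain and any dimension.
Let $\de$ be the distance to the boundary. For an open dense set of blow-up data we prove that
$$\|u(t)/\de^s\|_\infty\asymp\|\de^{1-s}\nabla u(t)\|_\infty\asymp (T-t)^{-(s-\alpha)/(\alpha-\gamma)},$$
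where $\alpha=(p-2s)/(p-1)$ and $\gamma\in(0,\alpha)$ solves an explicit transcendental equation.
No solution blows up more slowly, and threshold solutions blow up strictly faster.
The exponent $\gamma$ is a purely nonlocal effect: it cannot be read off from the scaling,
and it tends to $0$ as $s\to1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $\Omega\subset\R^n$, $n\ge1$, be a smooth bounded domain. We study the problem
\begin{equation}\label{P}
\begin{cases}
u_t+\Ds u=|\nabla u|^p&\text{in }\Omega\times(0,T),\\
u=0&\text{in }(\R^n\setminus\Omega)\times(0,T),\\
u(\cdot,0)=u_0\ge0,
\end{cases}
\end{equation}
where $\Ds v(x)=c_{n,s}\,{\rm p.v.}\int(v(x)-v(z))|x-z|^{-n-2s}dz$ has symbol $|\xi|^{2s}$.
This is the Bellman equation for the control of a stable process killed on leaving $\Omega$.
It is also a deterministic KPZ equation with anomalous diffusion \cite{KW}.

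For $s=1$ and $p>2$, the gradient of a large solution blows up on $\partial\Omega$ in finite time,
and the rate of this gradient blow-up (GBU) has been much studied. The estimate
$\|\nabla u(t)\|_\infty\ge c(T-t)^{-1/(p-2)}$ holds for all GBU solutions \cite{CG,GH,PS2}.
The reverse estimate is known for time-increasing solutions of inhomogeneous problems, in one dimension \cite{GH}
and in convex domains when $2<p<3$ \cite{AS}. In one dimension, threshold solutions can blow up faster \cite{PS2},
and all rates have been classified \cite{MS}. See \cite{Ch} for recent work in a half-space.

For $s<1$, a global viscosity solution exists if the boundary condition is understood in a generalized sense \cite{BT}.
Quaas and Rodr\'iguez \cite{QR} showed, under restrictions on $p$, that the boundary condition holds
for a short time and is later lost if $u_0$ is large. Weak solutions are studied in \cite{APPS}.
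Thus boundary singularities are known to form. However, to our knowledge,
{\bf neither their rate nor their profile has been found for any $s<1$}, even in one dimension.

\subsection{Main results: the blow-up rate and its stability}
We assume throughout that
\begin{equation}\label{range}
\frac12<s<1,\qquad 2s<p<\frac{s}{1-s},\qquad\text{so that}\qquad \alpha:=\frac{p-2s}{p-1}\in(0,s).
\end{equation}
Note that $(\alpha-1)p=\alpha-2s$ and $(\alpha-1)(p-1)=1-2s$. On the real line one has the classical formula
\begin{equation}\label{A}
\Ds y_+^\theta=A(\theta)y^{\theta-2s},\qquad
A(\theta)=\frac1\pi\Gamma(1+\theta)\Gamma(2s-\theta)\sin\pi(s-\theta),
\end{equation}
for $y>0$ and $-1<\theta<2s$, where $y_+^\theta=0$ for $y\le0$.
The function $A$ is concave, since $\theta\mapsto z^\theta$ is convex. It is positive on $(s-1,s)$ and vanishes at
both ends. Hence $A(\theta)/\theta$ decreases strictly from $\infty$ to $0$ on $(0,s)$.
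We define $\gamma\in(0,\alpha)$ and the constants $B,\beta,\kappa$ by
\begin{equation}\label{gamma}
\frac{A(\gamma)}{\gamma}=p\,\frac{A(\alpha)}{\alpha}=:B,\qquad
\beta=\frac{s-\alpha}{\alpha-\gamma},\qquad \kappa=\Bigl(\frac{A(\alpha)}\alpha\Bigr)^{1/(p-1)}.
\end{equation}

Let $\de$ be smooth and positive in $\Omega$ and equal to ${\rm dist}(\cdot,\partial\Omega)$ near $\partial\Omega$.
All powers of $\de$ are extended by $0$ outside $\Omega$, and $\nu=\nabla\de$ is the inner normal.
Initial data are taken in
$$Y_+=\{u_0\in C^3(\R^n):\ u_0\ge0,\ u_0=0\text{ outside }\Omega\},$$
with the $C^3$ topology. A regular solution behaves like $\de^s$ near $\partial\Omega$, so the relevant norms are
$$M(t)=\|u(t)/\de^s\|_{L^\infty(\Omega)},\qquad N(t)=\|\de^{1-s}\nabla u(t)\|_{L^\infty(\Omega)}.$$
Problem \eqref{P} has a unique maximal solution with $N$ locally bounded on $[0,T)$, where $T=T(u_0)$.
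Moreover $M+1\asymp N+1$, and both are unbounded if $T<\infty$ (see Section~2).

\begin{thm}\label{T1}
Let $u_0\in Y_+$ and assume $T=T(u_0)<\infty$. Then
\begin{equation}\label{lower}
\liminf_{t\to T}\,(T-t)^\beta M(t)>0.
\end{equation}
Furthermore, there exist $x_0\in\partial\Omega$ and $\eta>0$ such that
\begin{equation}\label{profile}
\frac{d}{dy}u(x_0+y\nu(x_0),T)=\kappa y^{\alpha-1}\bigl(1+O(y^\eta)\bigr)\quad\text{as }y\to0^+.
\end{equation}
\end{thm}

We say that $u_0\in Y_+$ is a {\bf stable GBU datum} if all data in some neighborhood of $u_0$ in $Y_+$
have a finite existence time and satisfy
\begin{equation}\label{upper}
\limsup_{t\to T}\,(T-t)^\beta M(t)<\infty.
\end{equation}

\begin{thm}\label{T2}
Let $\phi\in Y_+\setminus\{0\}$. There exists $\mu^*\in(0,\infty)$ such that
$T(\mu\phi)<\infty$ if and only if $\mu\ge\mu^*$. Moreover:

(i) For almost every $\mu>\mu^*$, $\mu\phi$ is a stable GBU datum. In particular,
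$$M(t)\asymp N(t)\asymp(T-t)^{-\beta}\quad\text{as }t\to T$$
for an open dense subset of $\{u_0\in Y_+: T(u_0)<\infty\}$.

(ii) For $u_0=\mu^*\phi$, we have $\lim_{t\to T}(T-t)^\beta M(t)=\infty$.
\end{thm}

\subsection{Discussion and remarks}\

(a) The equation is invariant under $u\mapsto r^{-\alpha}u(rx,r^{2s}t)$, which would give the exponent
$(s-\alpha)/2s$. Since $\alpha-\gamma<2s$, blow-up is always of type II.
For $p=2$ and $s=3/4$, for instance, $\alpha=1/2$, $\gamma\approx0.32$ and $\beta\approx1.4$,
while the self-similar exponent is $1/6$.

\smallskip
(b) For fixed $p>2$ and $s\to1$, we have $A(\theta)/\theta\to1-\theta$ for $\theta\in(0,1)$, and $B\to p/(p-1)>1$.
Hence $\gamma\to0$ and $\beta\to1/(p-2)$. When $s=1$, constants solve the linearized equation.
When $s<1$, the function $\mathbf 1_\Omega$ does not, because of jumps to the exterior, and its role is
taken by $\de^\gamma$. A rate governed by an indicial root also appears in the type II solutions of
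Herrero and Vel\'azquez \cite{HV} for the semilinear heat equation.

\smallskip
(c) We assume no symmetry, convexity or monotonicity in time. For $p>1$ and $1/2<s<1$, the range \eqref{range} is
exactly the one in which the half-line problem has a steady state $cy_+^\alpha$ with $c,\alpha>0$.

\smallskip
(d) We do not prove that $(T-t)^\beta M(t)$ has a limit in case (i), and we do not find the exact rate in case (ii).

\subsection{Ideas of proof}
We first bound $u_t$ and the tangential derivatives of $u$ by the maximum principle. On each normal line,
$u$ then solves the one-dimensional stationary equation up to a small error. This nonlocal equation cannot be integrated.
However, $g=y^{1-\alpha}u_y$ solves an equation of Fisher-KPP type, for which the constant $\kappa$ is stable.
This determines the drift of the linearized operator up to errors of power type.
We can then build barriers of size $\de^\gamma$ from both sides, with no loss in the exponent.
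The upper barrier gives $|u_t|\le C\de^\gamma$, hence \eqref{lower}. The lower barrier is a Hopf lemma at an almost singular point.
It gives \eqref{upper} wherever the monotone function $\mu\mapsto T(\mu\phi)$ is differentiable.

Three techniques that we use appear, for $s=1$ and a flat boundary, in Porretta and Souplet \cite{PS1} (see also \cite{LS}):
the reduction to the normal variable through maximum principle bounds, one-sided second order estimates
from the convexity of the nonlinearity, and barriers whose length scale depends on $(x,t)$.
The cusp barrier used for $u\le C\de^\alpha$ is of the type found in \cite{CLP,BKLT}.
Monotone families are a known route to generic statements; see e.g.\ \cite{FRS}.
For $s=1$ in one dimension, the link between the GBU rate and the continuity of $T$ is studied in \cite{PS2,MS}.

Section~2 contains the basic estimates, Section~3 the analysis on normal lines, and Section~4 the barriers.
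Theorems \ref{T1} and \ref{T2} are proved in Sections~5 and~6. Section~7 gives a formal interpretation of $\beta$.

\section{Preliminary properties}

Fix $K_0>0$ and consider data with $\|u_0\|_{C^3}\le K_0$. Unless otherwise stated, constants depend only on
$s,p,\Omega,K_0$. We fix $\rho_0\in(0,1)$ so small that $\{0<\de<2\rho_0\}$ is a tubular neighborhood in which $\de$ is the distance.
We use four known facts.

\smallskip
(F1) The solution $\psi$ of $\Ds\psi=1$ in $\Omega$, $\psi=0$ outside, is smooth in $\Omega$, with
$\psi\asymp\de^s$ and $|\nabla\psi|\le C\de^{s-1}$ \cite{RS1}.

(F2) The kernel $P$ of the Dirichlet semigroup $S(t)$ is positive. For $0<t\le1$ and $l=t^{1/2s}$, it satisfies \cite{CKS,KR}
$$P(t,x,z)\le C\Bigl(1\wedge\frac{\de(x)}l\Bigr)^s\frac{t}{(l+|x-z|)^{n+2s}},\qquad
|\nabla_xP|\le\frac{CP}{\de(x)\wedge l}.$$

(F3) Let $v_t+\Ds v=F$ in a cylinder. Suppose that $v$ and $\int|v|(1+|z|)^{-n-2s}dz$ are bounded there, and that
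$F$ is bounded in $L^\infty_tC^a_x$, $a\ge0$. Then $v$ is bounded in $L^\infty_tC^{a'}_x$ in smaller cylinders, for all $a'<a+2s$.
For $C^3$ data and $a'<3$, this holds up to the initial time.
This standard estimate follows by cutting off and using the free heat kernel; cf.\ \cite{FR}.

(F4) If $\Ds v=0$ in $\{z_n>0\}$ and $0\le v\le C(z_n)_+^s$ in $\R^n$, then $v$ is a multiple of $(z_n)_+^s$ \cite{RS2}.

\smallskip
We state the preliminary results first and prove them afterwards.

\begin{lem}\label{flat}
(i) Let $x=x_0+r\nu(x_0)$ with $x_0\in\partial\Omega$ and $0<r\le\rho_0$. Let $\theta>-1$, $a>0$, $\theta+a<2s$. Assume
$$h(x)=0,\qquad |D^2h|\le r^{\theta-2}\text{ in }B_{r/2}(x),\qquad\int_{B_R(x_0)}|h|\le R^{n+\theta+a}\ \text{ for }R\ge r.$$
Then $|\Ds h(x)|\le C(\theta,a)\,r^{\theta-2s+\eps}$, with $\eps=a(2-2s)/(n+2)$.

(ii) For $\theta\in(-1,0)\cup(0,s)$ there is $\eps>0$ such that, locally uniformly in $\theta$,
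\begin{equation}\label{powers}
\Ds\de^\theta=\de^{\theta-2s}\bigl(A(\theta)+O(\de^\eps)\bigr)\quad\text{in }\Omega.
\end{equation}
\end{lem}

\begin{prop}\label{local}
Problem \eqref{P} has a unique maximal classical solution $u\in C(\R^n\times[0,T))$ with $N$ locally bounded on $[0,T)$.
If $T<\infty$, then $N$ is unbounded. We have $S(t)u_0\le u(t)\le\|u_0\|_\infty$, and $T>5\tau$ for a constant $\tau>0$.
The time $T$ is lower semicontinuous on $Y_+$, and $u(t)\in L^\infty$ depends continuously on $u_0$ for $t<T$.
\end{prop}

\begin{prop}\label{apriori}
In $\Omega\times[0,T)$ we have
\begin{equation}\label{basic}
|u_t|\le Ce^{-ct},\qquad u\le C_0\de^\alpha,\qquad|\nabla u|\le C\de^{\alpha-1}.
\end{equation}
For some $\eps_0>0$, the functions $z\mapsto r^{-\alpha}u(x+rz,t)$, with $r={\rm dist}(x,\partial\Omega)$,
are uniformly bounded in $C^{1+2s+\eps_0}(B_{3/4})$. Finally, $cM\le N\le C(M+1)$.
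\end{prop}

The next result identifies $\lambda(t):=M(t)^{-1/(s-\alpha)}$ as the length scale of the singularity.

\begin{prop}\label{scale}
(i) There is $c_0>0$ such that, whenever $M(t)$ is large enough,
$$u(x_0+\ell_0\nu(x_0),t)\ge c_0\ell_0^\alpha\quad\text{for some }x_0\in\partial\Omega\text{ and }\ell_0\asymp\lambda(t).$$

(ii) For $\phi\in Y_+\setminus\{0\}$, the function $\mu\mapsto T(\mu\phi)$ is nonincreasing. It is finite exactly on
an interval $[\mu^*,\infty)$, with $0<\mu^*<\infty$.
\end{prop}

The linearized operator at $u$ is
$$\cL z=z_t+\Ds z-b\cdot\nabla z,\qquad b=p|\nabla u|^{p-2}\nabla u.$$
If $v$ is another solution of the equation, then
\begin{equation}\label{Lid}
\cL u_t=0,\qquad\cL\partial_iu=0,\qquad \cL u=-(p-1)|\nabla u|^p,\qquad\cL(v-u)\ge0.
\end{equation}
The last inequality is the convexity of $|\xi|^p$.

\begin{lem}\label{MP}
Let $0\le t_1<t_2<T$ and let $O\subset\Omega$ be open. Let $z$ be continuous in $\Omega\times[t_1,t_2]$,
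with $\cL z\ge0$ classically in $O\times(t_1,t_2]$. Assume that $z\ge0$ outside $O$ and at $t=t_1$, and that
$\liminf_{\de\to0}\de^{1-s}z\ge0$ uniformly in $t$. Then $z\ge0$.
\end{lem}

\begin{prop}\label{tangential}
Put $u_\nu=\nu\cdot\nabla u$. In $\{0<\de\le\rho_0\}\times[0,T)$ we have
\begin{equation}\label{tang}
|\nabla u-u_\nu\nu|\le C,\qquad u_\nu\ge-C.
\end{equation}
\end{prop}

Two elementary formulas will be used in the proofs. First, if $v=0$ outside $\Omega$, then
\begin{equation}\label{product}
\cL(av)=a\cL v+v(a_t-b\cdot\nabla a)+I[a,v],\qquad
I[a,v](x)=c_{n,s}\,{\rm p.v.}\!\int_\Omega\frac{(a(x)-a(z))v(z)}{|x-z|^{n+2s}}dz.
\end{equation}
Let $r={\rm dist}(x,\partial\Omega)$. The ball $B_{r/2}(x)$ contributes to $I$ at most
$Cr^{2-2s}(\|D^2a\|\|v\|+\|\nabla a\|\|\nabla v\|)$, with sup norms on that ball. Outside it we use
$\int_{B_R(x)}\de^\theta\le CR^{n+\theta}$, valid for $\theta>-1$ and $R\ge r/2$.

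Second, let $\Phi$ be concave, nondecreasing and smooth on $(0,\infty)$, with $\Phi(0)=0$. Then
\begin{equation}\label{concave}
\Ds\Phi(\psi)\ge c\,\de^{-2s}\bigl(\Phi(\psi)-\psi\Phi'(\psi)\bigr)\quad\text{in }\Omega.
\end{equation}
Indeed $\Phi(\psi(x))-\Phi(\psi(z))\ge\Phi'(\psi(x))(\psi(x)-\psi(z))$ for all $z$.
For $z\notin\Omega$, the two sides differ by the bracket in \eqref{concave}.

\begin{proof}[Proof of Lemma \ref{flat}]
(i) Split the integral at $|z-x|=\sigma r$, with $\sigma\le1/2$. This gives the bound
$Cr^{\theta-2s}(\sigma^{2-2s}+\sigma^{-n-2s}r^a)$. Take $\sigma=\frac12r^{a/(n+2)}$.

(ii) Take $x_0=0$, $\nu(x_0)=e_n$, and apply (i) to a multiple of $h=\de^\theta-(z_n)_+^\theta$.
The signed distance to $\partial\Omega$ is $z_n+O(|z|^2)$. If $\theta>0$, then $|h|\le C|z|^{2\theta}$ and we take $a=\theta$.
If $\theta<0$ and $R$ is small, the part of $B_R$ where $|z_n|\le CR^2$ contributes at most $CR^{n+1+2\theta}$ to $\int|h|$.
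In the rest of $B_R$ we have $|h|\le CR^2|z_n|^{\theta-1}$, which gives the same bound.
For other $R$ the integral is at most $CR^{n+\theta}$. So we may take $a=1+\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Let $X$ be the space of $v\in C(\R^n)\cap C^1(\Omega)$ vanishing outside $\Omega$, with norm $\|\de^{1-s}\nabla v\|_\infty$.
Put $\sigma=(1-s)p$, so that $1-s<\sigma<s$. If $|F|\le\de^{-\sigma}$, then (F2) gives
$$|\nabla S(t)F|\le C(\de\wedge l)^{-1}(1\wedge\de/l)^s(\de+l)^{-\sigma}\le C\de^{s-1}t^{-(s+\sigma)/2s}.$$
This singularity in $t$ is integrable. The map $v\mapsto\de^\sigma|\nabla v|^p$ is Lipschitz from bounded sets of $X$ to $L^\infty$.
So the contraction principle applies in $X$ to the Volterra equation
$$u(t)=u_0+\int_0^tS(t-t')\bigl(|\nabla u(t')|^p-\Ds u_0\bigr)dt'=S(t)u_0+\int_0^tS(t-t')|\nabla u(t')|^pdt'.$$
It gives existence, the blow-up alternative, the lower bounds for $T$ and $u$, and the continuity statements.

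Since $|\xi|^p$ has a locally H\"older gradient, iterating (F3) gives $u\in L^\infty_tC_x^{1+2s+\eps_0}$ locally in $\Omega\times[0,T)$.
Thus $u$ and $\partial_iu$ are classical solutions of their equations. Here $\partial_i$ commutes with $\Ds$ because $u(t)\in W^{1,1}(\R^n)$.
The comparison principle holds for continuous classical sub- and supersolutions, since their gradients agree at an
interior maximum of their difference. It gives uniqueness and $u\le\|u_0\|_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
{\bf Step 1.} {\it Time derivative.}
Comparison with $u_0\pm Ct$ gives $\|u(h)-u_0\|_\infty\le Ch$. At a positive maximum of a function $z$ vanishing outside
$\Omega$ we have $\Ds z\ge cz$. Hence $\|u(t+h)-u(t)\|_\infty\le Che^{-ct}$.
By (F3), $u_t$ is then a classical solution of $\cL u_t=0$ for $t>0$.

\smallskip
{\bf Step 2.} {\it Bound for $u$.}
Let $x_1\in\Omega$, $r={\rm dist}(x_1,\partial\Omega)$, and write $u(x_1,t)=mr^\alpha$, with $m>0$.
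Put $G(z)=(1-|z|^\alpha)_+^\alpha$ and $\varrho=\min(|z|,1-|z|)$. For $0<|z|<1$ we have $|\nabla G|\ge c\varrho^{\alpha-1}$.
Since $G\in C^\alpha(\R^n)$ and $|D^2G|\le C\varrho^{\alpha-2}$, we also have $|\Ds G|\le C\varrho^{\alpha-2s}$.

The function $r^{-\alpha}u(x_1+rz,t)-mG(z)$ is nonnegative at $z=0$ and for $|z|\ge1$.
It takes negative values near the point where the ball meets $\partial\Omega$, because $u=O(\de^s)$ and $s>\alpha$.
At its global minimum the equation gives
$$cm^p\varrho^{\alpha-2s}\le Cm\varrho^{\alpha-2s}+Cr^{2s-\alpha}.$$
Hence $m\le C$.

\smallskip
{\bf Step 3.} {\it Bound for $\nabla u$.}
Put $H=2C_0\de^{\alpha-1}-u\de^{-1}$, so that $H\asymp\de^{\alpha-1}$. Fix $T'<T$.
The ratio $|\nabla u|/H$ tends to $0$ at $\partial\Omega$, so it attains its maximum $K$ over $\Omega\times[0,T']$ at some $(x,t)$.
If $t=0$, then $K\le C$. Otherwise, for a suitable unit vector $e$, the function $KH-\partial_eu\ge0$ vanishes at $(x,t)$.
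Thus $\cL H\le0$ there, unless $K=0$.

We have $|b|\le CK^{p-1}\de^{1-2s}$ and $|I[\de^{-1},u]|\le C(1+K)\de^{\alpha-1-2s}$.
By \eqref{powers}, \eqref{Lid} and \eqref{product},
$$0\ge\cL H\ge\de^{\alpha-1-2s}\bigl(cK^p-C(1+K+K^{p-1})\bigr)\quad\text{at }(x,t).$$
So $K\le C$. The bounds on the rescaled functions now follow by iterating (F3).

\smallskip
{\bf Step 4.} {\it Comparison of $M$ and $N$.}
Integration gives $M\le CN$. Conversely, fix $t$ and let $v(z)=r^{-s}u(x+rz,t)$, with $r={\rm dist}(x,\partial\Omega)$.
Then $0\le v\le CM(1+|z|)^s$, and by \eqref{basic}, $|\Ds v|\le C(|\nabla v|+1)\le C(N+1)$ in $B_{1/2}$.
By (F3) and interpolation, $|\nabla v(0)|\le\eps(N+1)+C_\eps M$ for every $\eps>0$.
Take the supremum over $x$, with $\eps$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scale}]
Choose $k\in(0,1)$ with $s':=s(1-k)>\max(\alpha,(1-s)p)$. For $0<r\le r_0:=\max\de$, set
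$$\varphi_r=a\,r^{\alpha-s}\frac{\psi}{1+(\psi/r^s)^k}.$$
By (F1) and \eqref{concave}, in $\{0<\de\le r\}$ we have
$$\Ds\varphi_r\ge ca\,r^{\alpha-2s}(\de/r)^{-s'},\qquad|\nabla\varphi_r|^p\le Ca^pr^{\alpha-2s}(\de/r)^{-(1-s)p}.$$
We fix $a>0$ small, so that $\Ds\varphi_r-|\nabla\varphi_r|^p\ge c'r^{\alpha-2s}$ there. Consequently,
\begin{equation}\label{alt}
\text{if $\|u_t(t)\|_\infty<c'r^{\alpha-2s}$, a positive global maximum of $u(t)-\varphi_r$ lies in $\{\de>r\}$.}
\end{equation}

(i) We have $\varphi_r\le Cr^{\alpha-s}\de^s$. So $u(t)-\varphi_r$ has a positive maximum if $r$ is a large fixed multiple of $\lambda(t)$.
If $M(t)$ is large, then \eqref{alt} applies. At the maximum point, $\de>r$ and
$$cr^\alpha(\de/r)^{s'}\le\varphi_r<u\le C_0\de^\alpha.$$
Since $s'>\alpha$, this gives $\de\le Cr$ and $u\ge c_0\de^\alpha$.

(ii) Monotonicity follows from the comparison principle and $N\le C(M+1)$.
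For small $\mu$ we have $\mu\phi\le\varphi_{r_0}$, hence $u\le\varphi_{r_0}$ and $T=\infty$.
By \eqref{basic} and \eqref{alt} with $r=r_0$, there is $t_*=t_*(K_0)$ such that $u(t)\le\varphi_{r_0}$ for $t_*\le t<T$.
Thus $T>t_*$ implies $T=\infty$. By lower semicontinuity, the set of $\mu$ with $T(\mu\phi)=\infty$ is open.

It remains to show that $T<\infty$ for large $\mu$ (compare \cite{QR}). Let $\phi>0$ on $\overline B_{r_1}(x_1)$ and
$r_2={\rm dist}(x_1,\partial\Omega)>r_1$. For $0\le t\le r_2-r_1$ put
$$w=m(t)(1-|z|^2)_+^\alpha,\qquad z=\frac{x-x_1}{r_1+t},\qquad m(t)=m_0e^{-Kt}.$$
For $|z|<1$, with constants depending on $r_1,r_2$,
$$w_t+\Ds w-|\nabla w|^p\le-Kw+m(1-|z|)^{\alpha-2s}\bigl(C-cm^{p-1}|z|^p\bigr).$$
This is negative for $|z|\le1/2$ if $K$ is large, and then for $|z|\ge1/2$ if $m_0$ is large.
For large $\mu$ we get $u\ge w$. If $T>r_2-r_1$, this contradicts $u=O(\de^s)$ at time $r_2-r_1$.
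\end{proof}

\begin{proof}[Proof of Lemma \ref{MP}]
Here constants may depend on $t_2$, and $|b|\le C\de^{-(1-s)(p-1)}$. Put
$$\Psi=\de^{s-1}+\de^{s-1+a}+K\mathbf 1_\Omega.$$
Then $|b\cdot\nabla\Psi|\le C\de^{-1-(1-s)p}$. Recall that $A(s-1)=0<A(s-1+a)$ and $(1-s)p<s$.
For small $a>0$, \eqref{powers} thus gives $\cL\Psi\ge c\de^{-1-s+a}$ near $\partial\Omega$.
Since $\Ds\mathbf 1_\Omega\ge c$, we get $\cL\Psi>0$ in all of $\Omega$ for large $K$.
For $\eps>0$, the function $z+\eps\Psi$ is positive in $\Omega$ near $\partial\Omega$. It cannot have a negative minimum in
$O\times(t_1,t_2]$, since $\cL(z+\eps\Psi)\le0$ at such a point. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tangential}]
Let $V\in C_c^\infty(\R^n;\R^n)$ satisfy $V\cdot\nu\ge0$ on $\partial\Omega$. We show that $Z:=V\cdot\nabla u\ge-C(V)$.
The result follows by taking extensions of $\nu$ and of $\pm(e_i-\nu_i\nu)$.

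By \eqref{product} and Proposition \ref{apriori}, $|\cL Z|\le C\de^{\alpha-2s}$.
By \eqref{concave} and Young's inequality,
$$\cL\psi^{\alpha/s}\ge2c\de^{\alpha-2s}-C|\nabla u|^{p-1}\de^{\alpha-1}\ge c\de^{\alpha-2s}-C|\nabla u|^p.$$
In view of \eqref{Lid}, the bounded nonnegative function $\Theta=\psi^{\alpha/s}+K(\|u_0\|_\infty-u)$ satisfies
$\cL\Theta\ge c\de^{\alpha-2s}$ for large $K$. We conclude by applying Lemma \ref{MP} to $Z+C\Theta+C$,
once the condition at $\partial\Omega$ is checked.

Let $x_j\to x_0\in\partial\Omega$ and $t_j\le T'<T$. Let $r_j=\de(x_j)$ and let $x_j'$ be the projection of $x_j$ on $\partial\Omega$.
The functions $v_j(z)=r_j^{-s}u(x_j'+r_jz,t_j)$ vanish at $0$ and have bounded $C^s(\R^n)$ seminorms.
Moreover $\Ds v_j=O(r_j^{s-(1-s)p})\to0$ locally in $\{z\cdot\nu(x_0)>0\}$.
By (F3) and (F4), a subsequence converges in $C^1_{loc}$ of this half-space to $m(z\cdot\nu(x_0))_+^s$, with $m\ge0$.
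Along it, $r_j^{1-s}Z(x_j,t_j)\to ms\,V(x_0)\cdot\nu(x_0)\ge0$.
\end{proof}

\section{The profile in the normal direction}

Fix any $x_0\in\partial\Omega$ and $t<T$. Let $\chi$ be a cut-off function equal to $1$ for $y\le\rho_0/2$ and to $0$ for $y\ge\rho_0$.
Set $f(y)=0$ for $y\le0$, and
$$f(y)=\chi(y)\,u(x_0+y\nu(x_0),t),\qquad g(y)=y^{1-\alpha}f'(y)\qquad\text{for }y>0.$$
By Section~2,
\begin{equation}\label{fg}
0\le f\le C_0y^\alpha,\qquad f'\ge-C,\qquad|g|\le C.
\end{equation}
Since $t<T$, we also have $f=O(y^s)$ and $g\to0$ as $y\to0$, though not uniformly in $t$.

\begin{lem}\label{reduction}
There is $\eps>0$ such that $E:=\Ds f-|f'|^p$ satisfies
$$|E|+y|E'|\le Cy^{\alpha-2s+\eps}\quad\text{for }0<y\le\rho_0.$$
\end{lem}

\begin{proof}
Take $x_0=0$, $\nu(x_0)=e_n$ and $h(z)=u(z,t)-f(z_n)$. For small $|z|$, \eqref{tang} gives $|u(z,t)-f(\de(z))|\le C|z|$.
Since $f$ is bounded in $C^\alpha$, we also have $|f(\de(z))-f(z_n)|\le C|z|^{2\alpha}$.
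Thus $|h|\le C|z|^{\min(1,2\alpha)}$ in $\R^n$. For $y\le\rho_0/2$, Lemma \ref{flat}(i) with $\theta=\alpha$ gives
$\Ds h(ye_n)=O(y^{\alpha-2s+\eps})$.

At the point $ye_n$ we have $u_t=O(1)$ and, by \eqref{tang}, $|\nabla u|^p-|f'|^p=O(y^{1-2s})$.
This proves the bound on $E$, which is clear for $y\ge\rho_0/2$.
By Proposition \ref{apriori}, the functions $z\mapsto y^{2s-\alpha}E(yz)$ are uniformly bounded in $C^{1+\eps_1}([\frac12,\frac32])$
for some $\eps_1>0$. Interpolation gives the bound on $E'$, with a smaller $\eps$.
\end{proof}

\begin{prop}\label{normal}
(i) There is $\eta>0$ such that $g(y)\le\kappa+Cy^\eta$ for all $y>0$.

(ii) For each $m_0>0$ there are $m_1,\rho,\eta,C>0$ with the following property. If $f(\ell)\ge m_0\ell^\alpha$ for some $\ell>0$, then
\begin{align}
f(y)&\ge m_1y^\alpha&&\text{for }\ell\le y\le\rho,\label{nondeg}\\
g(y)&\ge\kappa-C(\ell/y)^\eta-Cy^\eta&&\text{for }y>0.\label{glow}
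\end{align}
\end{prop}

Since $g$ is bounded, these estimates remain true for any smaller $\eta>0$.

\begin{proof}
{\bf Step 1.} {\it Proof of \eqref{nondeg}.}
Fix $\theta$ with $\alpha<\theta<\min(s,\alpha+\eps)$. Let $a<m_0\ell^{\alpha-\theta}$ be positive.
Then $f-ay_+^\theta$ has a positive global maximum at some $\bar y\in(0,\rho_0)$.
The number $X=a\bar y^{\theta-\alpha}$ satisfies $X<f(\bar y)\bar y^{-\alpha}\le C_0$. By \eqref{A} and Lemma \ref{reduction},
$$A(\theta)X\le(\theta X)^p+C\bar y^\eps\le(\theta X)^p+CX/a.$$
If $a$ exceeds a large constant, it follows that $X\ge c$.

Now let $\Lambda\ell\le y\le\rho$, with $\Lambda$ large and $\rho$ small. The choice $a=C_0y^{\alpha-\theta}$ is admissible.
It gives $cy\le\bar y\le y$ and $f(\bar y)\ge c\bar y^\alpha$. Hence $f(y)\ge f(\bar y)-Cy\ge m_1y^\alpha$ if $\rho$ is small.
For $\ell\le y\le\min(\Lambda\ell,\rho)$ we use $f(y)\ge f(\ell)-Cy$ instead.

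\smallskip
{\bf Step 2.} {\it The equation at a contact point.}
The function $w=f'\in L^1(\R)$ satisfies $\Ds w=(|w|^p)'+E'$. Let $\Pi(y)=k_1y^{-\eta}+k_2y^\eta$, with $k_i\ge0$
and $0<\eta\le\min(\eps,\alpha/2)$. Let $m\in\R$, and suppose that
$$h:=w-y_+^{\alpha-1}(m\pm\Pi)$$
satisfies $h(\bar y)=h'(\bar y)=0$ at some $\bar y\in(0,\rho_0)$.

Differentiating \eqref{A} gives $A(\alpha-1)=-(2s-\alpha)\kappa^{p-1}$. At $\bar y$ we have $g=m\pm\Pi$ and $|yg'|\le\eta\Pi$.
Since $A$ is smooth and $g$ is bounded, at this point
\begin{align*}
y^{2s+1-\alpha}\Ds\bigl[y_+^{\alpha-1}(m\pm\Pi)\bigr]&=-(2s-\alpha)\kappa^{p-1}g+O(\eta\Pi),\\
y^{2s+1-\alpha}(|w|^p)'&=-(2s-\alpha)|g|^p+O(\eta\Pi).
\end{align*}
Therefore, at $\bar y$,
\begin{equation}\label{KPP}
y^{2s+1-\alpha}\Ds h=F(g)+O(\eta\Pi+y^\eps),\qquad F(g):=(2s-\alpha)(\kappa^{p-1}g-|g|^p).
\end{equation}
The implied constant does not depend on $\eta,k_1,k_2,m$. The function $F$ is concave and positive on $(0,\kappa)$,
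with $F(0)=F(\kappa)=0$ and $F'(\kappa)<0$.

\smallskip
{\bf Step 3.} {\it Proof of (i).}
Take $\Pi=Ky^\eta$ and suppose that $m:=\sup(g-\Pi)>\kappa$. The supremum is attained at some $\bar y\in(0,\rho_0)$.
With the sign $+$ we have $h\le0$, so $\Ds h(\bar y)\ge0$. At $\bar y$ we also have $F(g)\le-c(g-\kappa)\le-c\Pi$ and $y^\eps\le\Pi/K$.
This contradicts \eqref{KPP} if $\eta$ is small and $K$ is large.

\smallskip
{\bf Step 4.} {\it Proof of \eqref{glow}.}
Fix a constant $K\ge\kappa+\sup|g|$. Let $\rho_1\le\rho$ and
$$\Pi=K\bigl((\ell/y)^\eta+(y/\rho_1)^\eta\bigr).$$
Suppose that $m:=\min(g+\Pi)<\kappa$. At a minimum point $\bar y$ we have $\Pi<\kappa-g\le K$.
Hence $\ell<\bar y<\rho_1$ and $\bar y^\eps\le C\rho_1^\eps\Pi(\bar y)$.
With the sign $-$ we have $h\ge0$. Keeping only $(0,\bar y)$ in the integral that defines $\Ds h$, we get
$$-\bar y^{2s+1-\alpha}\Ds h(\bar y)\ge c_{1,s}\,\bar y^{-\alpha}\int_0^{\bar y}h
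=c_{1,s}\Bigl(\frac{f(\bar y)}{\bar y^\alpha}-\frac{g(\bar y)}\alpha\Bigr)+O(\eta\Pi(\bar y)).$$
The left side is also nonnegative. By \eqref{nondeg} and \eqref{KPP}, the value $g=g(\bar y)$ thus satisfies
\begin{equation}\label{contr}
\frac{F(g)+c_{1,s}(m_1-g/\alpha)_+}{\kappa-g}\le C(\eta+\rho_1^\eps).
\end{equation}
The left side of \eqref{contr} has a positive lower bound on $[-\eps_2,\kappa)$ for some $\eps_2>0$.
By \eqref{fg}, $-C\rho_1^{1-\alpha}\le g<\kappa$. So \eqref{contr} is impossible if $\eta$ and $\rho_1$ are small.
Hence $g\ge\kappa-\Pi$.
\end{proof}

\section{Barriers for the linearized equation}

Put $\mathcal B=\de^{2s-1}b\cdot\nu$, which is bounded by \eqref{basic}. Near $\partial\Omega$, \eqref{tang} gives
$\de^{1-\alpha}\nabla u=g\nu+O(\de^{1-\alpha})$ with $g\ge-C\de^{1-\alpha}$.
Since $B=p\kappa^{p-1}$, Proposition \ref{normal}(i) and \eqref{powers} show that, for small $\eta$ and for $\theta$ near $\gamma$,
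\begin{equation}\label{Bup}
\mathcal B\le B+C\de^\eta,\qquad
\cL\de^\theta=\de^{\theta-2s}\bigl(A(\theta)-\theta\mathcal B+O(\de^\eta)\bigr).
\end{equation}
Recall from \eqref{gamma} that $A(\theta)-B\theta$ has the sign of $\gamma-\theta$ on $(0,s)$.

In both lemmas below, $\tau\le t_0<T$ and $J=[t_0-\tau,t_0]$. The function $z$ is bounded and continuous in $\Omega\times J$,
vanishes outside $\Omega$, and satisfies $\cL z\ge0$ in $\Omega\times(t_0-\tau,t_0]$.

\begin{lem}\label{decay}
If $z\ge-1$ in $\Omega\times J$, then $z(\cdot,t_0)\ge-C\de^\gamma$.
\end{lem}

\begin{proof}
Let $\varphi=\de^\gamma-k\de^{\gamma+\eta/2}$. We take $k>0$ so small that $\varphi\ge\de^\gamma/2$ in $\Omega$ and $\varphi$ increases with $\de$.
By this monotonicity, we may replace $\mathcal B$ by its upper bound in \eqref{Bup}. This gives
$$\cL\varphi\ge\de^{\gamma-2s}(c\de^{\eta/2}-C\de^\eta)\ge1\quad\text{in }O=\{0<\de<\de_0\},$$
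for small $\de_0$. Apply Lemma \ref{MP} to $K\varphi+(t-t_0+\tau)z$, with $K$ large.
\end{proof}

The next lemma says that, above an almost singular point, a positive supersolution is at least of order $\de^\gamma$
down to the scale $\lambda(t_0)$.

\begin{lem}\label{hopf}
There is a constant $\de_1>0$ with the following property. Assume that $M(t_0)$ is large enough and that
$$z\ge1\ \text{ in }\{\de\ge\de_1\}\times J,\qquad z(\cdot,t_0-\tau)\ge-\de^\gamma.$$
Then there is $x\in\Omega$ with $\de(x)\asymp\lambda(t_0)$ and $z(x,t_0)\ge c\,\de(x)^\gamma$.
\end{lem}

\begin{proof}
{\bf Step 1.} {\it Lower bound for the drift.}
Write $\lambda=\lambda(t_0)$, and take $x_0,\ell_0$ from Proposition \ref{scale}(i).
By \eqref{nondeg}, $u(x_0+y\nu(x_0),t_0)\ge m_1y^\alpha$ for $\ell_0\le y\le\rho$. Put
$$R=R(x,t)=|x-x_0|+t_0-t.$$
Let $x$ be near $\partial\Omega$, with projection $x'$, and let $t\in J$. If $R$ is small, then \eqref{basic} and \eqref{tang} give
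$$u(x'+y\nu(x'),t)\ge m_1y^\alpha-CR\quad\text{for }\ell_0\le y\le\rho.$$
So Proposition \ref{normal}(ii) applies at $(x',t)$, with $m_0=m_1/2$ and some $\ell\asymp\lambda+R^{1/\alpha}$.
Fix $\eta$ small enough for that proposition and for \eqref{Bup}, with $\eta<\gamma/2$ and $\vartheta:=\eta/\alpha<s$. We obtain
\begin{equation}\label{Blow}
\mathcal B\ge B-CW\de^{-\eta}-C\de^\eta,\qquad W:=\lambda^\eta+R^\vartheta.
\end{equation}
When $R$ or $W\de^{-\eta}$ is not small, \eqref{Blow} holds because $\mathcal B$ is bounded.
Note that $\vartheta>\eta$, since $\alpha<1$.

\smallskip
{\bf Step 2.} {\it The subsolution.}
Fix a small $\eta'$ with $0<\eta'<\min(\eta,\vartheta-\eta)$, and set
$$\varphi=\de^\gamma+\de^{\gamma+\eta'}-KW\de^{\gamma-\eta}.$$
By \eqref{Bup} and \eqref{Blow}, near $\partial\Omega$,
\begin{equation}\label{sub1}
\cL(\de^\gamma+\de^{\gamma+\eta'})\le\de^{\gamma-2s}\bigl(-c\de^{\eta'}+C\de^\eta+CW\de^{-\eta}\bigr).
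\end{equation}
By \eqref{Bup}, we also have $\cL\de^{\gamma-\eta}\ge c\de^{\gamma-\eta-2s}$ near $\partial\Omega$.
Since $R\ge|x-x_0|\ge\de$ there,
$$|W_t|+|\nabla W|\le C\de^{\vartheta-1},\qquad|D^2W|\le C\de^{\vartheta-2},\qquad|W(x,t)-W(\tilde x,t)|\le|x-\tilde x|^\vartheta.$$
As $\vartheta+\gamma-\eta<2s$, these bounds give $|I[W,\de^{\gamma-\eta}]|\le C\de^{\vartheta+\gamma-\eta-2s}$.
Using $|b|\le C\de^{1-2s}$ in \eqref{product}, we get
\begin{equation}\label{sub2}
\cL(W\de^{\gamma-\eta})\ge\de^{\gamma-2s}\bigl(cW\de^{-\eta}-C\de^{\vartheta-\eta}\bigr).
\end{equation}
We first fix $K$ so large that \eqref{sub2} absorbs the term in $W$ in \eqref{sub1}.
We then fix $\de_1$ so small that the term $-c\de^{\eta'}$ dominates the rest. Thus $\cL\varphi\le0$ in $\{0<\de<\de_1\}\times J$.

\smallskip
{\bf Step 3.} {\it Comparison.}
Let $C_1=\sup_\Omega(\de^\gamma+\de^{\gamma+\eta'})$, so that $\varphi\le C_1$.
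At $t=t_0-\tau$ we have $W\ge\tau^\vartheta$. After reducing $\de_1$, we therefore have
$\varphi\le-C_1\de^\gamma$ in $\{\de<\de_1\}$ at that time. Lemma \ref{MP} gives $C_1z\ge\varphi$.
At $x=x_0+y\nu(x_0)$, with $y=\Lambda\lambda$,
$$\varphi(x,t_0)\ge y^\gamma\bigl(1-K\Lambda^{-\eta}-Ky^{\vartheta-\eta}\bigr)\ge y^\gamma/2,$$
provided $\Lambda$ is a large constant and $\lambda$ is small.
\end{proof}

\section{Proof of the main results: the lower estimate}

Applying Lemma \ref{decay} to multiples of $\pm u_t$, we obtain
\begin{equation}\label{utgamma}
|u_t|\le C\de^\gamma\quad\text{in }\Omega\times[\tau,T).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{apriori}, $u(t)$ converges as $t\to T$, uniformly and in $C^1_{loc}(\Omega)$.
There are times $t_j\to T$ with $M(t_j)\to\infty$. Proposition \ref{scale}(i) provides $x_j\in\partial\Omega$ and $\ell_j\to0$
to which Proposition \ref{normal} applies with $m_0=c_0$. Along a subsequence $x_j\to x_0$, and \eqref{profile} follows in the limit.
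By integration,
\begin{equation}\label{final}
u(x_0+y\nu(x_0),T)\ge c_1y^\alpha\quad\text{for small }y>0,\qquad c_1=\kappa/2\alpha.
\end{equation}
Take $y=K(T-t)^{1/(\alpha-\gamma)}$, with $K$ large and $t$ close to $T$. By \eqref{utgamma},
$$u(x_0+y\nu(x_0),t)\ge c_1y^\alpha-C(T-t)y^\gamma\ge c_1y^\alpha/2.$$
Hence $M(t)\ge c_1y^{\alpha-s}/2=c(T-t)^{-\beta}$.
\end{proof}

\section{Proof of the main results: the upper estimate and its stability}

We first show that time slopes, measured in units of $\de^\gamma$, are almost nondecreasing.

\begin{lem}\label{slopes}
There is a modulus of continuity $\omega$, depending only on $s,p,\Omega,K_0$, such that
$$D(t):=\frac{u(t+h_2)-u(t)}{h_2}-\frac{u(t)-u(t-h_1)}{h_1}\ge-\omega(h_1+h_2)\,\de^\gamma$$
whenever $0<h_1,h_2\le\tau$ and $3\tau\le t<T-h_2$.
\end{lem}

\begin{proof}
By (F3), $u_{tt}$ is bounded on compact subsets of $\Omega\times[\tau,3\tau]$, uniformly in the data.
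Together with \eqref{utgamma}, this gives a uniform modulus of continuity $\omega_0$ for $t\mapsto u_t(t)\in L^\infty$ on $[\tau,3\tau]$.
Thus $D(2\tau)\ge-\omega_0(h_1+h_2)$. The last inequality in \eqref{Lid}, applied to the two time translates of $u$, gives $\cL D\ge0$.
By Lemma \ref{MP}, $D\ge-\omega_0(h_1+h_2)$ for $t\ge2\tau$. We conclude by Lemma \ref{decay}.
\end{proof}

In the rest of this section, $u_0\in Y_+$ is fixed with $T=T(u_0)<\infty$, and $K_0=2\|u_0\|_{C^3}+2$.
We write $\tilde u,\tilde T,\tilde M,\tilde\lambda$ for the quantities associated with a nearby datum $\tilde u_0$.
Constants may now depend on $u_0$.

\begin{prop}\label{cont}
If $\liminf_{t\to T}(T-t)^\beta M(t)<\infty$, then the existence time is continuous at $u_0$.
\end{prop}

\begin{proof}
Let $t_j\to T$ with $M(t_j)\le K(T-t_j)^{-\beta}$. With $x_0$ as in \eqref{final}, put
$$y_j=\theta(T-t_j)^{1/(\alpha-\gamma)},\qquad x_j=x_0+y_j\nu(x_0),$$
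where $K\theta^{s-\alpha}=c_1/4$. Then $u(x_j,t_j)\le M(t_j)y_j^s\le c_1y_j^\alpha/4$.
By \eqref{final}, for large $j$ there is $t_j'\in(t_j,T)$ such that
\begin{equation}\label{slope}
\frac{u(x_j,t_j')-u(x_j,t_j)}{t_j'-t_j}>\frac{c_1y_j^\alpha}{2(T-t_j)}=2my_j^\gamma,\qquad m:=c_1\theta^{\alpha-\gamma}/4.
\end{equation}
Take any $h\in(0,\tau)$ with $\omega(2h)\le m$. Then fix $j$ so large that $T-t_j<h$ and $C_0y_j^{\alpha-\gamma}<mh$.
For $\tilde u_0$ close to $u_0$, we have $\tilde T>t_j'$, and $\tilde u$ also satisfies \eqref{slope}.
If $\tilde T>t_j'+h$, then Lemma \ref{slopes} gives
$$\tilde u(x_j,t_j'+h)\ge mhy_j^\gamma>C_0y_j^\alpha,$$
contradicting \eqref{basic}. Hence $\tilde T\le T+h$. Lower semicontinuity is already known.
\end{proof}

\begin{prop}\label{stable}
If $\liminf_{\eps\to0^+}\eps^{-1}\bigl(T-T((1+\eps)u_0)\bigr)<\infty$, then $u_0$ is a stable GBU datum.
\end{prop}

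\begin{proof}
{\bf Step 1.} {\it Choice of the neighborhood.}
Since $\tilde u\ge S(t)\tilde u_0$, there is $c_2>0$ such that, for all $\tilde u_0$ near $u_0$,
$$\tilde u\ge c_2\quad\text{in }\{\de\ge\de_1\}\times[\tau,\min(\tilde T,T+1)).$$
By assumption there is $K>0$ such that $T((1+\eps)u_0)>T-K\eps$ for a sequence $\eps\to0$.
Put $c_3=c_2/(2K+2)$. We fix one such $\eps<1$, so small that
\begin{equation}\label{epschoice}
(K+2)\eps\le\tau,\qquad\omega((K+2)\eps)\,\bigl(1+\sup\de^\gamma\bigr)\le c_3.
\end{equation}
By lower semicontinuity, in a smaller neighborhood $\mathcal U$ of $u_0$ we also have
$$\tilde T>T-\eps,\qquad T((1+\eps)\tilde u_0)>T-K\eps.$$

\smallskip
{\bf Step 2.} {\it If $\tilde u_0\in\mathcal U$ and $\tilde T\le T+\eps$, then $\tilde u$ satisfies \eqref{upper}.}
Let $v$ be the solution with datum $(1+\eps)\tilde u_0$. Since $p>1$, the function $(1+\eps)\tilde u$ is a subsolution,
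so $v\ge(1+\eps)\tilde u$. Let $t_0\in(\tilde T-\eps,\tilde T)$, so that $t_0>4\tau$. Put
$$h_1=(K+1)\eps,\qquad h_2=\frac{\tilde T-t_0}2,\qquad
z(t)=\frac{v(t-h_1)-\tilde u(t)}{h_1}+\frac{\tilde u(t+h_2)-\tilde u(t)}{h_2}.$$
Since $t_0-h_1<T-K\eps$, the function $z$ is defined on $J=[t_0-\tau,t_0]$.
By \eqref{Lid}, it is a supersolution of the equation linearized at $\tilde u$. By Lemma \ref{slopes},
$$z(t)\ge\frac{\tilde u(t-h_1)}{K+1}-\omega((K+2)\eps)\,\de^\gamma\quad\text{for }t\in J.$$
In view of \eqref{epschoice}, $z\ge c_3$ in $\{\de\ge\de_1\}\times J$, and $z\ge-c_3\de^\gamma$ in $\Omega\times J$.

By Theorem \ref{T1}, $\tilde M(t_0)\to\infty$ as $t_0\to\tilde T$. So Lemma \ref{hopf} applies to $z/c_3$ for $t_0$ close to $\tilde T$.
At the point it provides, \eqref{basic} and $h_2\le h_1$ give
$$c\,\de^\gamma\le z\le2C_0\de^\alpha/h_2,\qquad\de\asymp\tilde\lambda(t_0).$$
Therefore $\tilde T-t_0\le C\tilde\lambda(t_0)^{\alpha-\gamma}=C\tilde M(t_0)^{-1/\beta}$, which is \eqref{upper}.

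\smallskip
{\bf Step 3.} {\it Conclusion.}
Step 2 applies to $u_0$ itself. By Proposition \ref{cont}, the existence time is then continuous at $u_0$.
Hence $\tilde T\le T+\eps$ for all $\tilde u_0$ close to $u_0$, and Step 2 applies to all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The number $\mu^*$ is given by Proposition \ref{scale}(ii).

(i) The monotone function $\mu\mapsto T(\mu\phi)$ has a finite derivative at almost every $\mu>\mu^*$.
At each such $\mu$, Proposition \ref{stable} applies to $\mu\phi$. The set of stable GBU data is open by definition.
If $T(u_0)<\infty$, this set contains $\mu u_0$ for almost every $\mu>1$, which proves density.
The two-sided estimate follows from \eqref{lower}, \eqref{upper} and Proposition \ref{apriori}.

(ii) We have $T(\mu^*\phi)<\infty$, while $T(\mu\phi)=\infty$ for $\mu<\mu^*$.
So the existence time is discontinuous at $\mu^*\phi$, and Proposition \ref{cont} gives the claim.
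\end{proof}

\section{A heuristic explanation of the exponent}

This section is formal and is not used in the proofs. On the half-line, $U=\kappa y^\alpha/\alpha$ is a singular steady state.
The operator linearized at $U$ is $\Ds-By^{1-2s}\partial_y$. It annihilates $y^{\alpha-1}$, which comes from translations, and $y^\gamma$.
One therefore expects a regular steady state $V$, with $V\sim y^s$ at $0$ and $U-V\sim cy^\gamma$ at infinity.

If the solution follows the rescaled states $\lambda^\alpha V(y/\lambda)$ as $\lambda=\lambda(t)\to0$, then
$$u\approx\lambda^{\alpha-s}y^s\ \text{ for }y\ll\lambda,\qquad u\approx U(y)-c\lambda^{\alpha-\gamma}y^\gamma\ \text{ for }y\gg\lambda.$$
The coefficient of $y^\gamma$ is driven by the outer region, where nothing singular happens at time $T$.
It should be Lipschitz in time, as \eqref{utgamma} reflects, and should typically reach zero with nonzero speed.
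This gives $\lambda^{\alpha-\gamma}\asymp T-t$, and hence $M\asymp\lambda^{\alpha-s}\asymp(T-t)^{-\beta}$.
For a threshold solution the coefficient reaches zero tangentially, and blow-up is faster.

\begin{thebibliography}{99}
\bibitem{APPS} B. Abdellaoui, I. Peral, A. Primo, F. Soria, On the KPZ equation with fractional diffusion: global regularity and existence results, arXiv:1904.04593.
\bibitem{AS} A. Attouchi, Ph. Souplet, Gradient blow-up rates and sharp gradient estimates for diffusive Hamilton-Jacobi equations, Calc. Var. PDE 59 (2020).
\bibitem{BKLT} G. Barles, S. Koike, O. Ley, E. Topp, Regularity results and large time behavior for integro-differential equations with coercive Hamiltonians, Calc. Var. PDE 54 (2015).
\bibitem{BT} G. Barles, E. Topp, Existence, uniqueness and asymptotic behavior for nonlocal parabolic problems with dominating gradient terms, SIAM J. Math. Anal. 48 (2016).
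\bibitem{CLP} I. Capuzzo Dolcetta, F. Leoni, A. Porretta, H\"older estimates for degenerate elliptic equations with coercive Hamiltonians, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{Ch} L. D. Chabi, Local existence and blow-up behavior for the diffusive Hamilton-Jacobi equation in a half-space with unbounded initial data, arXiv:2606.25624.
\bibitem{CKS} Z.-Q. Chen, P. Kim, R. Song, Heat kernel estimates for the Dirichlet fractional Laplacian, J. Eur. Math. Soc. 12 (2010).
\bibitem{CG} G. Conner, C. Grant, Asymptotics of blowup for a convection-diffusion equation with conservation, Differential Integral Equations 9 (1996).
\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, Regularity theory for general stable operators: parabolic equations, J. Funct. Anal. 272 (2017).
\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020).
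\bibitem{GH} J.-S. Guo, B. Hu, Blowup rate estimates for the heat equation with a nonlinear gradient source term, Discrete Contin. Dyn. Syst. 20 (2008).
\bibitem{HV} M. A. Herrero, J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, C. R. Acad. Sci. Paris 319 (1994).
\bibitem{KW} G. Karch, W. A. Woyczy\'nski, Fractal Hamilton-Jacobi-KPZ equations, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{KR} T. Kulczycki, M. Ryznar, Gradient estimates of Dirichlet heat kernels for unimodal L\'evy processes, Math. Nachr. 291 (2018).
\bibitem{LS} Y.-X. Li, Ph. Souplet, Single-point gradient blow-up on the boundary for diffusive Hamilton-Jacobi equations in planar domains, Comm. Math. Phys. 293 (2010).
\bibitem{MS} N. Mizoguchi, Ph. Souplet, Complete classification of gradient blow-up and recovery of boundary condition for the viscous Hamilton-Jacobi equation, arXiv:2110.12934.
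\bibitem{PS1} A. Porretta, Ph. Souplet, The profile of boundary gradient blow-up for the diffusive Hamilton-Jacobi equation, Int. Math. Res. Not. (2017); arXiv:1508.06766.
\bibitem{PS2} A. Porretta, Ph. Souplet, Blow-up and regularization rates, loss and recovery of boundary conditions for the superquadratic viscous Hamilton-Jacobi equation, J. Math. Pures Appl. 133 (2020).
\bibitem{QR} A. Quaas, A. Rodr\'iguez, Analysis of the attainment of boundary conditions for a nonlocal diffusive Hamilton-Jacobi equation, Discrete Contin. Dyn. Syst. 38 (2018); arXiv:1804.05121.
\bibitem{RS1} X. Ros-Oton, J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary, J. Math. Pures Appl. 101 (2014).
\bibitem{RS2} X. Ros-Oton, J. Serra, Regularity theory for general stable operators, J. Differential Equations 260 (2016).
\end{thebibliography}
\end{document}
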